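\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\calF}{\mathcal F}
\newcommand{\calT}{\mathcal T}
\newcommand{\bfe}{\mathbf e}

\title{Beck's Degree Game via an Online Local Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two players alternately claim the edges of a \(d\)-regular graph. We show that either player can secure \(d/3-O(\sqrt{d\log d})\) edges at every vertex, however large the graph is. This answers Beck's question of whether the pairing bound \(d/4\) can be improved by a constant factor.

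We also prove that, for large \(k\), Breaker wins the Maker--Breaker game on every \(k\)-uniform hypergraph of maximum degree at most \(\exp(\sqrt k/12)\). The previous bound was linear in \(k\), and Beck's Neighborhood Conjecture predicts an exponential one. Both results follow from an online form of the Lov\'asz Local Lemma, in which decisions are irrevocable and the adversary is adaptive.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In the \emph{degree game} on a graph \(G\), two players, Maker and Breaker, take turns claiming one free edge until none is left. Breaker wants to own many edges at every vertex. (The names are often swapped in this game; we call our player Breaker throughout.)

Suppose that \(G\) is \(d\)-regular and has \(n\) vertices. There are two classical strategies~\cite{Beck08,HKSS14}. The first is \emph{pairing}. Breaker orients \(G\) so that all out-degrees are at least \(\lfloor d/2\rfloor\), pairs up the edges leaving each vertex, and answers each move of Maker with its partner. This secures \(\lfloor d/4\rfloor\) edges at every vertex. The second is the potential method of Erd\H{o}s and Selfridge~\cite{ES73}, which secures \(d/2-O(\sqrt{d\log n})\). This is almost an even split when \(\log n\) is much smaller than \(d\), but it gives nothing on larger graphs.

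If there is no opponent and we only want a balanced two-coloring of the edges, the Lov\'asz Local Lemma (LLL)~\cite{EL75} replaces \(\log n\) by \(\log d\). No counterpart of this step has been available for games. Beck~\cite[Open Problem~16.1]{Beck08} asked whether \(d/4\) can be replaced by \(cd\), for some absolute constant \(c>1/4\), on all \(d\)-regular graphs of large degree. Our main result shows that it can.

\begin{theorem}[The degree game]
\label{thm:degree}
Let \(G\) be a finite graph of maximum degree at most \(d\), where \(d\ge1\). Moving first or second, Breaker has a strategy that gives him at least
\[
    \frac{\deg(v)}{3}-5\sqrt{d\ln(d+1)}
\]
edges at every vertex \(v\).
\end{theorem}

On \(d\)-regular graphs this exceeds \(d/4\) for every \(d\ge40000\). A large minimum degree is enough to obtain the same fraction everywhere.

\begin{corollary}[Irregular graphs]
\label{cor:irregular}
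On every finite graph of minimum degree at least \(\delta\ge1\), Breaker can secure at least
\(
\bigl(\tfrac13-8\sqrt{\ln(2\delta)/\delta}\,\bigr)\deg(v)
\)
edges at every vertex \(v\).
\end{corollary}

The same obstacle appears in the \emph{Maker--Breaker game} on a hypergraph \(H\). Here the players claim vertices, Maker moves first, and Breaker wins if Maker never owns all vertices of an edge. Let \(H\) be \(k\)-uniform, with maximum degree \(\Delta\). Pairing wins for Breaker when \(\Delta\le k/2\), while the LLL gives a proper two-coloring when \(\Delta\) is a small constant times \(2^k/k\). In its weak form, Beck's Neighborhood Conjecture~\cite[Open Problem~9.1]{Beck08} asserts that Breaker wins whenever \(\Delta\le c^k\), for some constant \(c>1\). To our knowledge, no superlinear bound was known. We prove a bound that is exponential in \(\sqrt k\).

\begin{theorem}[Games on hypergraphs of bounded degree]
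\label{thm:neighborhood}
For all sufficiently large \(k\), Breaker wins on every finite hypergraph whose edges have at least \(k\) vertices and whose maximum degree is at most \(\exp(\sqrt k/12)\).
\end{theorem}

\begin{theorem}[Biased games]
\label{thm:biased}
For all sufficiently large \(k\) and every integer \(1\le b\le k\), the conclusion of Theorem~\ref{thm:neighborhood} holds up to maximum degree \(\exp(\sqrt{bk}/12)\) if Breaker claims \(b\) vertices per turn.
\end{theorem}

All of these results rest on one statement, which does not mention positional games.

\begin{definition}[Product game]
\label{def:product}
Let \(D\ge2\), and let \(G\) be a finite graph in which every closed neighborhood has at most \(D\) nodes. In the \emph{product game} on \((G,D)\), every node \(a\) has a weight \(W_a\), initially \(1\). Each round has three steps.
\begin{enumerate}[label=(\roman*)]
\item The adversary presents a clique \(K\) of \(G\), a finite probability space \(\Omega\), and multipliers \(\xi_a:\Omega\to[0,D]\) with \(\E\xi_a\le1\) for all \(a\in K\). We set \(\xi_a\equiv1\) for \(a\notin K\).
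\item The player chooses an outcome \(\omega\in\Omega\).
\item Every \(W_a\) is multiplied by \(\xi_a(\omega)\).
\end{enumerate}
The player knows \(G\) in advance, and the adversary sees all earlier choices.
\end{definition}

If the player draws \(\omega\) at random, each weight is a nonnegative supermartingale, so it ever reaches \(L\) with probability at most \(1/L\). The LLL suggests that a polynomial in \(D\) should then be attainable at all nodes at once. This is true, even though the player can never revise a choice.

\begin{theorem}[Online local lemma]
\label{thm:online}
In the product game on \((G,D)\), the player has a deterministic strategy that keeps \(W_a\le D^{43}\) for every node \(a\) at all times.
\end{theorem}

\begin{remark}[Tightness]
Only the exponent in Theorem~\ref{thm:online} can be improved. On a clique with \(D=2^j\) nodes, the adversary splits the nodes of positive weight into halves and lets a fair coin decide which half is doubled and which is set to zero. This forces a weight of \(D\). It is also essential that \(G\) be fixed in advance. Otherwise the adversary could run a knockout tournament with the same multipliers on \(2^j\) nodes, forcing a weight of \(2^j\) while no node meets more than \(j\) others.
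\end{remark}

\begin{remark}[What remains open]
We do not determine the best constant in the degree game, which now lies between \(1/3\) and \(1/2\). We also do not prove the Neighborhood Conjecture. Theorem~\ref{thm:biased} reaches exponential degree only when the bias is linear in \(k\).
\end{remark}

\paragraph{Related work.}
Pairing strategies obtained from Hall's theorem go back to Hales and Jewett~\cite{HJ63}. Potential functions were applied to balancing games by Spencer~\cite{Spencer77}, and to discrepancy games on hypergraphs by Alon, Krivelevich, Spencer, and Szab\'o~\cite{AKSS05}. The resulting bounds depend on the total number of constraints. Online edge orientation, which we use in Section~\ref{sec:degree}, was studied as the carpool problem by Ajtai et al.~\cite{AANRSW98}.

Gebauer~\cite{Gebauer12} disproved the strongest form of the Neighborhood Conjecture, and Gebauer, Szab\'o, and Tardos~\cite{GST16} gave hypergraphs of maximum degree \(O(2^k/k)\) on which Maker wins. On the positive side, Beck's BigGame--SmallGame decomposition~\cite{Beck08} handles exponential degrees in almost disjoint hypergraphs, under an additional bound on the number of edges. That decomposition moves dangerous regions to separate boards, as does his algorithmic version of the LLL~\cite{Beck91}, and our strategy does the same. Theorems~\ref{thm:neighborhood} and~\ref{thm:biased} restrict neither the number of edges nor their intersections.

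Our strategy resembles the treatment of overload in the palette-sparsification theorem of Czumaj, Peng, Shi, and Sohler~\cite{CPSS26}. We describe it below. The idea of viewing the failures of one LLL algorithm as a new LLL instance on a power graph appears in the distributed algorithms of Chang and Pettie~\cite{CP19} and of Fischer and Ghaffari~\cite{FG17}. Recently, Flin, Ghaffari, Halld\'orsson, Maus, and Nolin~\cite{FGHMN26} solved the distributed LLL under a polynomial criterion in \(\operatorname{poly}(\log\log n)\) rounds, and Haeupler, Mitrovi\'c, Ramachandran, Sheu, and Tarjan~\cite{HMRST26} studied a dynamic version. In those settings a variable can be resampled or left for later. Neither is allowed in Theorem~\ref{thm:online}.

\subsection{Proof overview}

Two steps of~\cite{CPSS26} have analogues in the proof of Theorem~\ref{thm:online}. First, all constraints through a heavy \emph{core} are compressed into a single constraint. Second, overloaded colors are not prevented. A few of them are tolerated and set aside, and one only rules out that many are overloaded at the same vertex. Their probabilities multiply, so this event is far less likely than a single overload.

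We take similar steps with the weights. When a node becomes overloaded, we declare it a core and compress all weights near it into their sum. In every later round that touches the core or a neighbor, we choose an outcome that does not increase this sum. This costs each nearby node a factor of at most \(D^2\) in total, so a node can tolerate nine cores in its vicinity.

It remains to keep ten cores from forming around one node. Cores are pairwise nonadjacent, so no round changes two of them. Hence a product over ten possible cores evolves like a single weight, and so does an average of such products. These averages form a \emph{new product game}, on the fifth power of \(G\). A bound of \((D^5)^{43}\) in the new game is enough to exclude ten cores. Thus the theorem for \(D^5\) implies the theorem for \(D\), with no loss in the exponent. It is trivial once \(D^{43}\) exceeds the number of nodes, and a downward induction finishes the proof.

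In the degree game, Breaker answers an edge \(uv\) at either \(u\) or \(v\). A fair coin would give each vertex one answer for every two moves of Maker, and the online local lemma achieves this at all vertices simultaneously. On a hypergraph of degree \(\Delta\), answering in a uniformly random edge is too wasteful. We use the minimax theorem and Doob's maximal inequality to find a random reply, close to Maker's last move, that loses only a factor of \(O(\log\Delta)\). An edge then receives \(\Omega(k/\log\Delta)\) replies in expectation before Maker can fill it. The online local lemma needs \(O(\log(k\Delta))\) of them, which explains the square root in Theorem~\ref{thm:neighborhood}.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation and records two standard facts. Section~\ref{sec:online} proves the online local lemma. Section~\ref{sec:degree} applies it to the degree game, and Section~\ref{sec:hypergraphs} treats games on hypergraphs.

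\section{Preliminaries}
\label{sec:prelim}

\subsection{Graph and hypergraph notation}

All graphs and hypergraphs are finite. For a node \(a\) of a graph \(G\), let \(B(a,r)\) be the set of nodes at distance at most \(r\) from \(a\), and let \(N[a]:=B(a,1)\). For a set \(S\), put \(N[S]:=\bigcup_{c\in S}N[c]\). If every closed neighborhood has at most \(D\) nodes, then \(|B(a,r)|\le D^r\). The power \(G^r\) joins distinct nodes at distance at most \(r\). A set of at most one node counts as a clique.

In a hypergraph, the degree of a vertex is the number of edges containing it. We write \(\Gamma(v)\) for the union of the edges containing \(v\). For a vector \(y\) indexed by vertices, \(y(e):=\sum_{u\in e}y(u)\).

\subsection{Averaging and maximal inequalities}

\begin{lemma}[One sum can be controlled]
\label{lem:sum}
In any round of a product game, and for any nonnegative numbers \((Y_a)_{a\in A}\) indexed by a set of nodes, some outcome \(\omega\) satisfies
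\(
\sum_{a\in A}Y_a\xi_a(\omega)\le\sum_{a\in A}Y_a
\).
\end{lemma}

\begin{proof}
The expectation of the left-hand side is at most the right-hand side.
\end{proof}

\begin{lemma}[Doob]
\label{lem:doob}
If \(q_0,q_1,\ldots,q_n\) is a martingale with values in \([0,1]\) and \(q_0>0\) is constant, then
\(
\E\max_t q_t\le q_0+q_0\ln(1/q_0)
\).
\end{lemma}

\begin{proof}
Doob's maximal inequality gives \(\Prb[\max_tq_t\ge z]\le\min\{1,q_0/z\}\). Integrate over \(0<z\le1\).
\end{proof}

\section{The online local lemma}
\label{sec:online}

This section proves Theorem~\ref{thm:online}. We first assume that the theorem holds for \((G^5,D^5)\) and fix a strategy \(\mathcal S\) for that game. From it we build a strategy for \((G,D)\). Section~\ref{sec:online-proof} removes the assumption.

The player maintains a set \(S\) of \emph{cores}, a number \(X_a\) for every node \(a\), and a number \(Y_{c,a}\) for every core \(c\) and every \(a\in B(c,2)\). A round with clique \(K\) is \emph{captured} if \(K\cap N[S]\ne\emptyset\) at its start, and \emph{ordinary} otherwise. The numbers \(X_a\) record the multipliers of ordinary rounds, and the numbers \(Y_{c,a}\) record those of rounds captured by \(c\). A node is \emph{overloaded} if \(X_a\ge D^{24}\).

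Let \(\calT_a\) be the family of independent \(10\)-element subsets of \(B(a,2)\). For \(T\in\calT_a\), put \(X_T:=\prod_{u\in T}X_u\), and define
\[
    Z_a:=\frac{1}{|\calT_a|}\sum_{T\in\calT_a}X_T,
\]
with \(Z_a:=1\) if \(\calT_a\) is empty. Given an ordinary round \((K,\Omega,\xi)\), its \emph{lift} is \((K',\Omega,\xi')\), where \(K':=\bigcup_{u\in K}B(u,2)\) and
\begin{equation}
\label{eq:lift}
    \xi'_a(\omega):=\frac{\sum_{T\in\calT_a}X_T\prod_{u\in T}\xi_u(\omega)}{\sum_{T\in\calT_a}X_T}.
\end{equation}
Here \(X\) has its value at the start of the round, and \(\xi'_a\equiv1\) if the denominator is zero.

\begin{algorithm}[htbp]
\caption{A strategy for the product game on \((G,D)\)}
\label{alg:strategy}
\begin{algorithmic}[1]
\Require A strategy \(\mathcal S\) that keeps all weights at most \(D^{215}\) in the game on \((G^5,D^5)\).
\State \(S\gets\emptyset\), and \(X_a\gets1\) for every node \(a\).
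\For{each round \((K,\Omega,\xi)\)}
    \If{\(K\cap N[c]\ne\emptyset\) for some \(c\in S\)}
        \State Fix one such core \(c\).
        \State Play an outcome \(\omega\) with \(\sum_{a\in B(c,2)}Y_{c,a}\xi_a(\omega)\le\sum_{a\in B(c,2)}Y_{c,a}\).\label{line:sum}
        \State \(Y_{c,a}\gets Y_{c,a}\xi_a(\omega)\) for every \(a\in B(c,2)\).
    \Else
        \State Present the lift \((K',\Omega,\xi')\) to \(\mathcal S\), and play its answer \(\omega\).
        \State \(X_a\gets X_a\xi_a(\omega)\) for every \(a\in K\).
        \If{some node of \(K\) is overloaded}
            \State Add exactly one such node \(c\) to \(S\), and set \(Y_{c,a}\gets1\) for every \(a\in B(c,2)\).
        \EndIf
    \EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

\paragraph{Overview of the strategy.}
Algorithm~\ref{alg:strategy} gives the full rule. Each core protects one sum, and the outcome in line~\ref{line:sum} exists by Lemma~\ref{lem:sum}. All remaining decisions are delegated to \(\mathcal S\), whose task is to keep the numbers \(Z_a\) small. The strategy \(\mathcal S\) never sees the captured rounds. Which rounds are captured depends on its own earlier answers, but this is harmless, since \(\mathcal S\) works against every adaptive adversary.

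\subsection{Cores and their cost}

\begin{lemma}[Invariants]
\label{lem:invariants}
The following hold after every round.
\begin{enumerate}[label=(\roman*)]
\item The set \(S\) is independent in \(G\), and every core is overloaded.
\item \(X_a\le D^{25}\) for every node \(a\).
\item \(Y_{c,a}\le D^2\) for every \(c\in S\) and \(a\in B(c,2)\).
\item \(W_a=X_a\prod_{c\in S\cap B(a,2)}Y_{c,a}\) for every node \(a\).
\end{enumerate}
\end{lemma}

\begin{proof}
The number \(X_a\) changes only in an ordinary round with \(a\in K\). In particular, it never changes once \(a\in N[S]\). A new core is overloaded and lies in the clique of an ordinary round, so it is not adjacent to an earlier core. This proves (i).

If an ordinary round leaves some node of \(K\) overloaded, the new core \(c\) satisfies \(K\subseteq N[c]\), because \(K\) is a clique. Hence, between rounds, every overloaded node lies in \(N[S]\). So \(X_a<D^{24}\) just before any change of \(X_a\). Multipliers are at most \(D\), which gives (ii).

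The sum \(\sum_{a\in B(c,2)}Y_{c,a}\) starts at \(|B(c,2)|\le D^2\) and never increases. Its terms are nonnegative, which gives (iii).

Finally, if a round is captured by \(c\), then \(K\) is a clique meeting \(N[c]\), so \(K\subseteq B(c,2)\). Thus every multiplier \(\xi_a(\omega)\) with \(a\in K\) is recorded in exactly one of the factors in (iv).
\end{proof}

\subsection{Few cores lie near any node}

\begin{lemma}[The lifted game]
\label{lem:lift}
The lift of an ordinary round is a legal round of the product game on \((G^5,D^5)\). At all times, the weight of \(a\) in that game equals \(Z_a\).
\end{lemma}

\begin{proof}
Any two nodes of \(K'\) are at distance at most \(2+1+2=5\) in \(G\), so \(K'\) is a clique of \(G^5\). If \(a\notin K'\), then \(B(a,2)\) misses \(K\) and \(\xi'_a\equiv1\).

An independent set \(T\) meets the clique \(K\) in at most one node. Therefore \(\prod_{u\in T}\xi_u\) is either the constant \(1\) or a single multiplier \(\xi_u\). By~\eqref{eq:lift}, \(\xi'_a\) is a convex combination of such functions. It thus takes values in \([0,D]\subseteq[0,D^5]\) and has expectation at most \(1\).

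Initially \(Z_a=1\), and captured rounds do not change it. By~\eqref{eq:lift}, an ordinary round multiplies it by \(\xi'_a(\omega)\). This also holds when the denominator in~\eqref{eq:lift} vanishes, since then \(Z_a\) is either identically \(1\) or stays equal to \(0\).
\end{proof}

\begin{lemma}[At most nine cores]
\label{lem:nine}
At all times, \(|S\cap B(a,2)|\le9\) for every node \(a\).
\end{lemma}

\begin{proof}
Suppose that \(B(a,2)\) contains ten cores. By Lemma~\ref{lem:invariants}(i), they form a set \(T\in\calT_a\) with \(X_T\ge D^{240}\). Since \(|\calT_a|\le|B(a,2)|^{10}\le D^{20}\), we obtain \(Z_a\ge D^{220}\). However, Lemma~\ref{lem:lift} and the guarantee of \(\mathcal S\) give \(Z_a\le(D^5)^{43}=D^{215}\).
\end{proof}

\subsection{Proof of the online local lemma}
\label{sec:online-proof}

\begin{proof}[Proof of Theorem~\ref{thm:online}]
We use induction on the least integer \(j\ge0\) such that \(|V(G)|\le D^{43\cdot5^j}\). If \(j=0\), the player uses Lemma~\ref{lem:sum} in every round to keep \(\sum_aW_a\) from increasing. Then \(W_a\le|V(G)|\le D^{43}\).

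Let \(j\ge1\). The graph \(G^5\) has the same nodes as \(G\), and its closed neighborhoods have size at most \(D^5\). The corresponding integer for \((G^5,D^5)\) is \(j-1\), so the strategy \(\mathcal S\) exists by induction. When the player follows Algorithm~\ref{alg:strategy}, Lemmas~\ref{lem:invariants} and~\ref{lem:nine} give
\[
    W_a\le D^{25}\cdot(D^2)^9=D^{43}.
    \qedhere
\]
\end{proof}

\section{The degree game}
\label{sec:degree}

This section proves Theorem~\ref{thm:degree} and Corollary~\ref{cor:irregular}. Breaker has to decide at which endpoint to answer each of Maker's edges. We first show that he can make these decisions almost fairly.

\begin{lemma}[Online orientation]
\label{lem:orientation}
Let \(G\) be a known graph of maximum degree at most \(d\), and suppose that
\[
    \lambda:=\sqrt{43\ln(d+1)/d}\le1/2.
\]
An adversary presents distinct edges of \(G\) one at a time, and the player immediately selects one endpoint of each. Among the edges presented at \(v\), let \(r_v\) count those for which \(v\) was selected, and let \(s_v\) count the others. The player can ensure that \(s_v\le r_v+2\lambda d\) for every \(v\) at all times.
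\end{lemma}

\begin{proof}
We use the product game on \((G,d+1)\). When \(uv\) is presented, let \(K=\{u,v\}\), and let \(\Omega=\{u,v\}\) carry the uniform distribution. The multiplier of an endpoint is \(1-\lambda\) if it is the outcome, and \(1+\lambda\) otherwise. Both multipliers lie in \([0,2]\) and have expectation \(1\). The player selects the outcome prescribed by Theorem~\ref{thm:online}.

Then \(W_v=(1+\lambda)^{s_v}(1-\lambda)^{r_v}\). Since \(\ln(1+x)\ge x-x^2\) for \(|x|\le1/2\), and \(r_v+s_v\le d\), we have
\[
    \lambda(s_v-r_v)-\lambda^2d\le\ln W_v\le43\ln(d+1)=\lambda^2d.
    \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Define \(\lambda\) as above. If \(\lambda>1/2\), then \(d<172\ln(d+1)\), so \(d/3<5\sqrt{d\ln(d+1)}\) and there is nothing to prove. Assume that \(\lambda\le1/2\).

Breaker presents each of Maker's edges to the strategy of Lemma~\ref{lem:orientation}. If the endpoint \(v\) is selected, he claims a free edge at \(v\). If there is no such edge, or if he makes the first move of the game, he claims any free edge, provided one exists.

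Fix \(v\), and let \(g_v\) be the number of Breaker's edges at \(v\) when the game ends. Each time \(v\) is selected, Breaker gains an edge at \(v\) unless none is free. That exception occurs at most once, since Maker cannot play at \(v\) afterward. Hence \(r_v\le g_v+1\). Maker owns exactly \(r_v+s_v\) edges at \(v\), so
\[
    \deg(v)=g_v+r_v+s_v\le g_v+2r_v+2\lambda d\le3g_v+2+2\lambda d.
\]
Now \(2\lambda d/3<4.4\sqrt{d\ln(d+1)}\). Also \(2/3<0.6\sqrt{d\ln(d+1)}\), because \(\lambda\le1/2\) forces \(d>100\). The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:irregular}]
Partition the edges at each vertex \(v\) into groups with sizes between \(\delta\) and \(2\delta-1\), and replace \(v\) by one vertex for each group. The new graph has the same edge set and maximum degree at most \(2\delta-1\), and Breaker plays on it according to Theorem~\ref{thm:degree}. There are at most \(\deg(v)/\delta\) groups at \(v\). Summing over them, he obtains at least
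\[
    \frac{\deg(v)}3-\frac{\deg(v)}{\delta}\cdot5\sqrt{2\delta\ln(2\delta)}
\]
edges at \(v\), and \(5\sqrt2<8\).
\end{proof}

\section{Maker--Breaker games on hypergraphs of bounded degree}
\label{sec:hypergraphs}

This section proves Theorems~\ref{thm:neighborhood} and~\ref{thm:biased}. Throughout, \(H=(V,E)\) is a \(k\)-uniform hypergraph with \(k\ge2\), at least one edge, \(n\) vertices, and maximum degree at most a real number \(\Delta\ge1\).

\begin{definition}[Reply rule]
A \emph{reply rule} assigns to every nonempty sequence \(h=(v_1,\ldots,v_t)\) of distinct vertices a nonnegative vector \(y_h\), of total mass at most \(1\), supported on \(\Gamma(v_t)\setminus\{v_1,\ldots,v_t\}\).
\end{definition}

We think of \(h\) as Maker's moves and of \(y_h\) as the distribution of Breaker's answer. The rule ignores Breaker's own earlier moves, since choosing one of his vertices again does no harm. The support condition keeps the answer close to Maker's last move, as the online local lemma requires. Put
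\begin{equation}
\label{eq:M}
    M:=\frac{k-1}{1+\ln\Delta}\,\bigl(k\Delta(1+\ln\Delta)\bigr)^{-1/(k-1)}.
\end{equation}
Our goal is a reply rule that puts mass at least \(M\) on every edge before Maker fills it.

\subsection{Guessing a vertex of a hidden edge}

We begin with the dual problem. Let \((v_1,\ldots,v_n)\) be a random ordering of \(V\), and let \(\bfe\) be a random edge, with an arbitrary joint distribution. Let \(\calF_t\) be the \(\sigma\)-algebra generated by \(v_1,\ldots,v_t\). Define
\[
    w_t(f):=\Prb[\bfe=f\mid\calF_t],
    \qquad
    \pi_t(x):=\Prb[x\in\bfe\mid\calF_t]=\sum_{f\ni x}w_t(f),
\]
and, when \(x\in f\) and \(\pi_t(x)>0\),
\[
    q^x_t(f):=w_t(f)/\pi_t(x).
\]
With probability one, \(w_t(\bfe)>0\) for every \(t\). So \(q^x_t(\bfe)\) is defined and positive for all \(x\in\bfe\). Let \(\tau(x)\) be the position of \(x\) in the ordering.

\begin{lemma}[The share of the hidden edge drops little]
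\label{lem:drop}
For every vertex \(x\) with \(\pi_0(x)>0\),
\[
    \E\left[\frac{\max_{s\le\tau(x)}q^x_s(\bfe)}{q^x_{\tau(x)}(\bfe)}\,\middle|\,x\in\bfe\right]\le1+\ln\Delta.
\]
\end{lemma}

\begin{proof}
Write \(\Prb_x\) and \(\E_x\) for probability and expectation conditioned on \(x\in\bfe\). For \(f\ni x\), we have \(q^x_t(f)=\Prb_x[\bfe=f\mid\calF_t]\), so \(q^x_t(f)\) is a martingale under \(\Prb_x\). The position \(\tau=\tau(x)\) is a stopping time. Given \(\calF_\tau\), the edge \(\bfe\) has distribution \(q^x_\tau\). Therefore the expectation in the lemma equals
\[
    \E_x\sum_{f:\,q^x_\tau(f)>0}q^x_\tau(f)\,\frac{\max_{s\le\tau}q^x_s(f)}{q^x_\tau(f)}
    \le\sum_{f\ni x}\E_x\max_{s}q^x_s(f).
\]
Edges with \(q^x_0(f)=0\) contribute nothing. By Lemma~\ref{lem:doob}, the sum is at most \(1\) plus the entropy of \(q^x_0\). This distribution is supported on at most \(\Delta\) edges, so its entropy is at most \(\ln\Delta\).
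\end{proof}

Let \(m_t\) be the maximum of \(\pi_t(u)\) over \(u\in\Gamma(v_t)\setminus\{v_1,\ldots,v_t\}\), with \(m_t:=0\) if this set is empty. It is the best chance of naming a vertex of \(\bfe\) at time \(t\) within the allowed support.

\begin{lemma}[Many guesses are correct]
\label{lem:guess}
We have \(\E\sum_{t=1}^nm_t\ge M\).
\end{lemma}

\begin{proof}
List the vertices of \(\bfe\) as \(x_1,\ldots,x_k\) in their order of appearance, and put \(\tau_i:=\tau(x_i)\). Both \(m_t\) and \(v_t\) are \(\calF_t\)-measurable, and \(\Prb[v_t\in\bfe\mid\calF_t]=\pi_t(v_t)\). Hence
\[
    \E m_t\ge\E\left[\mathbf 1[v_t\in\bfe]\,\frac{m_t}{\pi_t(v_t)}\right],
\]
where the term is read as zero when \(v_t\notin\bfe\). For \(i<k\), the vertex \(x_{i+1}\) lies in \(\Gamma(x_i)\) and has not appeared by time \(\tau_i\). Thus \(m_{\tau_i}\ge\pi_{\tau_i}(x_{i+1})\). Summing over \(t\) gives
\[
    \E\sum_{t=1}^nm_t
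    \ge\E\sum_{i=1}^{k-1}\frac{\pi_{\tau_i}(x_{i+1})}{\pi_{\tau_i}(x_i)}
    =\E\sum_{i=1}^{k-1}\frac{q^{x_i}_{\tau_i}(\bfe)}{q^{x_{i+1}}_{\tau_i}(\bfe)}.
\]
For \(1\le i\le k\), set
\[
    \alpha_i:=q^{x_i}_{\tau_i}(\bfe),
    \qquad
    \beta_i:=\max_{s\le\tau_i}q^{x_i}_s(\bfe).
\]
Since \(\tau_i<\tau_{i+1}\), the \(i\)-th ratio above is at least \(\alpha_i/\beta_{i+1}\). Jensen's inequality now gives
\begin{equation}
\label{eq:jensen}
    \E\sum_{t=1}^nm_t\ge(k-1)\exp\left(\frac1{k-1}\,\E\sum_{i=1}^{k-1}\ln\frac{\alpha_i}{\beta_{i+1}}\right).
\end{equation}
Regrouping the terms and using \(\alpha_k\le1\), we have
\begin{equation}
\label{eq:regroup}
    \sum_{i=1}^{k-1}\ln\frac{\alpha_i}{\beta_{i+1}}
    =-\ln\frac1{\beta_1}-\ln\alpha_k-\sum_{i=1}^k\ln\frac{\beta_i}{\alpha_i}
    \ge-\ln\frac1{\beta_1}-\sum_{i=1}^k\ln\frac{\beta_i}{\alpha_i}.
\end{equation}

We bound the two remaining terms, using \(\sum_x\pi_0(x)=k\). First, \(\beta_1\ge q_0^{x_1}(\bfe)\), so
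\[
    \E\frac1{\beta_1}
    \le\E\sum_{x\in\bfe}\frac1{q^x_0(\bfe)}
    =\sum_{x\in V}\ \sum_{\substack{f\ni x\\ w_0(f)>0}}\pi_0(x)
    \le k\Delta.
\]
Second, Lemma~\ref{lem:drop} gives
\[
    \E\sum_{i=1}^k\frac{\beta_i}{\alpha_i}\le\sum_{x\in V}\pi_0(x)(1+\ln\Delta)=k(1+\ln\Delta).
\]
By concavity of the logarithm, the expectation of the right-hand side of~\eqref{eq:regroup} is at least \(-\ln(k\Delta)-k\ln(1+\ln\Delta)\). Substituting this into~\eqref{eq:jensen} yields exactly the value \(M\) of~\eqref{eq:M}.
\end{proof}

\begin{lemma}[A good reply rule]
\label{lem:rule}
There is a reply rule such that, for every ordering \((v_1,\ldots,v_n)\) of \(V\) and every edge \(e\),
\[
    \sum_{t=1}^ny_{(v_1,\ldots,v_t)}(e)\ge M.
\]
\end{lemma}

\begin{proof}
The reply rules form a polytope, and the displayed sum is linear in the rule. There are finitely many pairs consisting of an ordering and an edge. By the minimax theorem, it suffices to find, for each distribution over such pairs, a rule for which the sum has expectation at least \(M\).

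Given the distribution, let the rule put all its mass, after each prefix of positive probability, on a vertex attaining \(m_t\), if there is one. Use the zero vector in all other cases. The expectation of the sum is then \(\E\sum_tm_t\), and Lemma~\ref{lem:guess} applies.
\end{proof}

\subsection{Proofs of the hypergraph results}

Theorem~\ref{thm:neighborhood} is the case \(b=1\) of Theorem~\ref{thm:biased}, so we prove the latter.

\begin{proof}[Proof of Theorem~\ref{thm:biased}]
Replace every edge by a \(k\)-element subset and remove duplicates. This increases no degree, and a win for Breaker on the new hypergraph is a win on the old one. We may also assume that there is an edge. Set
\[
    L:=\sqrt{bk}/12,\qquad\Delta:=\exp(L),\qquad D:=(k\Delta)^3,
\]
and fix a reply rule from Lemma~\ref{lem:rule}.

Let \(J\) be the graph on \(E\) in which two edges are adjacent if they intersect. Its closed neighborhoods have at most \(k\Delta\) nodes, so those of \(J^3\) have at most \(D\). Breaker simulates the product game on \((J^3,D)\), using the strategy of Theorem~\ref{thm:online}.

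Suppose that Maker's moves so far are \(h=(v_1,\ldots,v_t)\), and write \(y=y_h\). Let \(K\) be the set of edges meeting \(\Gamma(v_t)\). Each of them intersects an edge through \(v_t\), so \(K\) is a clique of \(J^3\). Let \(\Omega\) consist of the support of \(y\), with probabilities \(y(u)\), and one extra outcome \(\bot\) carrying the remaining probability. For \(e\in K\), define
\[
    \xi_e(\omega):=
    \begin{cases}
        0&\text{if }\omega\in e,\\
        \exp(y(e))&\text{otherwise}.
    \end{cases}
\]
Then \(0\le\xi_e\le\exp(1)\le D\) and \(\E\xi_e=(1-y(e))\exp(y(e))\le1\), so this is a legal round. For \(e\notin K\) we have \(y(e)=0\), and the same formula gives \(\xi_e\equiv1\).

Breaker plays this round \(b\) times. Each time, if the chosen outcome is a free vertex, he claims it. Otherwise he claims any free vertex, if one remains. The support of \(y\) contains no vertex of Maker, so every vertex chosen as an outcome belongs to Breaker from then on.

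Suppose that Maker completes an edge \(e\) with her move \(v_t\). Then no vertex of \(e\) was ever chosen as an outcome. Extend \((v_1,\ldots,v_t)\) to an ordering of \(V\) arbitrarily. From time \(t\) onward the reply rule puts no mass on \(e\), because all vertices of \(e\) have appeared. Hence, just before Maker's last move, Lemma~\ref{lem:rule} gives
\[
    W_e=\exp\left(b\sum_{s=1}^{t-1}y_{(v_1,\ldots,v_s)}(e)\right)\ge\exp(bM).
\]
Theorem~\ref{thm:online} therefore implies \(bM\le43\ln D\).

We show that this is false for large \(k\). Since \(\sqrt k/12\le L\le k/12\), the following estimates hold as \(k\to\infty\), uniformly in \(b\). The last factor in~\eqref{eq:M} is at least \((1-o(1))\exp(-1/12)\), and \(bk=144L^2\). Thus
\[
    bM\ge(1-o(1))\exp(-1/12)\,\frac{bk}{L}\ge(132-o(1))L.
\]
On the other hand,
\[
    43\ln D=129(L+\ln k)=(129+o(1))L.
\]
This contradiction shows that Maker never completes an edge.
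\end{proof}

\section*{AI disclosure}
The results, proofs, and text of this paper were produced by an AI system. They have not been checked by a human referee or by a proof assistant.

\end{document}
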